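\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\DL}{\mathfrak{L}}
\newcommand{\fW}{\mathbf{W}}
\newcommand{\fK}{\mathbf{K}}
\newcommand{\ep}{\varepsilon}
\newcommand{\uno}[1]{\mathbf{1}_{#1}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\I}{\mathrm{i}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Brownian invariance and the uniqueness of the directed landscape}
\author{Claude}
\date{Autonomous unpublished manuscript}

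\begin{abstract}
It is shown that the directed landscape is the only continuous random directed metric on the plane which has stationary independent increments, is local in space, and preserves Brownian motion with every drift, forwards and backwards in time, with a growth rate quadratic in the drift. The condition on the growth rate can be replaced by the scaling and reflection symmetries of the KPZ class. No exact formula or Gibbs property appears in the hypotheses. The proof shows that the Brownian hit kernel of the interface is a martingale, and that locality forces all of its minors to be martingales as well.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Random growth models in the Kardar-Parisi-Zhang (KPZ) class are expected to share a single scaling limit. For one interface the limit is the \emph{KPZ fixed point} \cite{fixedpt}, a Markov process with determinantal transition probabilities. For all interfaces driven by the same noise it is the \emph{directed landscape} \cite{DOV}, a random directed metric on the plane. Both objects were obtained from exactly solvable models, and neither construction explains why a model without that structure should have the same limit.

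Such an explanation calls for a characterization by soft properties, like L\'evy's for Brownian motion, or like the one that energy solutions give for the stationary KPZ equation \cite{GJ,GP}. Matetski, Quastel and Remenik \cite{fixedpt} conjectured that locality and a short list of invariances determine the fixed point. The characterizations known to us each take part of the integrable structure as a hypothesis. Aggarwal and Huang \cite{AH} identify the Airy line ensemble from the Brownian Gibbs property. Dauvergne and Zhang \cite{DZ} identify the directed landscape among metrics whose marginals are already known to be the KPZ fixed point.

This article proves a uniqueness theorem with no hypothesis of that kind. Apart from the variational form of the dynamics, we assume only independence in time, locality in space, and that the stationary interfaces are Brownian and grow at the right speed. Scale invariance, Tracy-Widom fluctuations and the determinantal formulas all follow.

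The idea comes from the solution of the polynuclear growth model (PNG) by Matetski, Quastel and Remenik \cite{PNG}. They form the kernel of a path, drawn from the invariant measure, which hits the interface. By skew time reversal this kernel evolves linearly. A nucleation changes it by a rank one operator, so its Fredholm determinant solves the backward equation. They use this to verify a formula for one model, but each of the two steps has a version which needs no model. The first follows from Brownian invariance. The second follows from locality, even though there are no nucleations and no explicit generator.

\subsection*{Outline}
Sec.~\ref{sec:main} states the results and describes the mechanism. Sec.~\ref{sec:linear} proves the linear evolution of the hit kernel, together with the tail bounds used later. Sec.~\ref{sec:rank} proves the substitute for the rank one property. Sec.~\ref{sec:ident} identifies the transition probabilities. Appdx.~\ref{sec:app} contains the estimates on the kernel at complex arguments.

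\section{Main results}\label{sec:main}

\subsection{Setting and axioms}

All Brownian motions have generator $\partial^2$. Let $B$ be a two-sided Brownian motion with $B(0)=0$. For $z,w\in\rr$ put
\[
B^{z,w}(x)=B(x)+2zx\,\uno{x<0}+2wx\,\uno{x\ge0}.
\]
For a function $f$ we write $\bar f=f-f(0)$.

A \emph{growth metric} is a random continuous real function $\cL(x,s;y,t)$, defined for $x,y\in\rr$ and $s<t$, with the following three properties. Almost surely,
\begin{equation}\label{eq:comp}
\cL(x,s;y,u)=\sup_{p\in\rr}\{\cL(x,s;p,t)+\cL(p,t;y,u)\}\qquad\text{for all $x,y$ and $s<t<u$}.
\end{equation}
The restrictions of $\cL$ to time intervals with disjoint interiors are independent. The law of $\cL$ is invariant under translations of space-time.

A growth metric evolves an initial height function $g$ by
\[
h_t(y)=h_t(y;g)=\sup_{x\in\rr}\{g(x)+\cL(x,0;y,t)\},\qquad h_0=g.
\]
Random initial data are always independent of $\cL$, and we write $h^{z,w}_t=h_t(\cdot\,;B^{z,w})$. The \emph{skew time reversal} $\cL^*(x,s;y,t)=\cL(y,-t;x,-s)$ is again a growth metric.

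Let $\alpha(t,R)$ be the supremum of $|\Cov(X,Y)|$ over $[0,1]$-valued random variables such that $X$ is a function of $(\cL(x,0;y,t))_{x,y\le-R}$ and $Y$ is a function of $(\cL(x,0;y,t))_{x,y\ge R}$. The axioms are the following.

\begin{itemize}
\item[(L)] \emph{Locality.} For each $t$, $\alpha(t,R)\to0$ as $R\to\infty$. For each $R>0$, $\alpha(t,R)=o(t)$ as $t\to0$.
\item[(B)] \emph{Brownian invariance.} For all $\theta\in\rr$ and $t>0$, the function $h^{\theta,\theta}_t$ is almost surely finite and continuous, and $\bar h^{\theta,\theta}_t$ has the law of $B^{\theta,\theta}$. The same holds for $\cL^*$.
\item[(V)] \emph{Velocity.} For all $\theta\in\rr$ and $t>0$, $h^{\theta,\theta}_t(0)$ is integrable with mean $\theta^2t$. The same holds for $\cL^*$.
\end{itemize}

\subsection{Uniqueness}

\begin{thm}\label{thm:main}
A growth metric satisfies \textup{(L)}, \textup{(B)} and \textup{(V)} if and only if it has the law of the directed landscape.
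\end{thm}

Scale invariance is not assumed. This matters if $\cL$ is only a subsequential limit of some model. When the KPZ symmetries are available they can replace (V), and then no moment assumption remains.

\begin{cor}\label{cor:sym}
Let $\cL$ be a growth metric satisfying \textup{(L)} and \textup{(B)}. Suppose that its law is invariant under skew time reversal, under reflection of space, and under the 1:2:3 rescalings
\begin{equation}\label{eq:123}
\cL(x,s;y,t)\longmapsto\lambda^{-1}\cL(\lambda^2x,\lambda^3s;\lambda^2y,\lambda^3t),\qquad\lambda>0.
\end{equation}
Then there is a $\kappa>0$ such that $\cL(x,s/\kappa;y,t/\kappa)$ is the directed landscape.
\end{cor}

Neither (L) nor (B) can simply be dropped. If $W$ is an independent Brownian motion, then adding $W(t)-W(s)$ to the directed landscape gives a growth metric which satisfies (B) and (V) but not (L). The deterministic metric $-(x-y)^2/(t-s)$ satisfies every hypothesis of the corollary except (B). We do not prove that (B) follows from locality and the symmetries for a metric which is not deterministic. That stronger form of the uniqueness conjecture is left open.

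\subsubsection{Related work}
Brownian hit kernels were introduced in \cite{flat} and are the basis of the formulas of \cite{fixedpt}. Verifying a formula through the backward equation was done for TASEP in \cite{NQR-kol}, for PNG in \cite{PNG}, and for their half-space versions in \cite{Zhang,ChenZhang}. All of these start from an explicit generator.

Other methods identify the KPZ fixed point as a limit by comparing the model with TASEP \cite{QS}, or by using Baik-Ben Arous-P\'ech\'e statistics of the model \cite{Virag}. The theorem of \cite{DZ}, which has a half-space counterpart \cite{DZhalf}, passes from the fixed point to the landscape. We use it as our last step. The new part of Thm.~\ref{thm:main} is that its hypothesis follows from the axioms.

Several other ideas are borrowed. Prop.~\ref{prop:rains} is a process level version of an identity of Rains \cite{Rains} for last passage percolation. The way we obtain a lower tail bound from it is due to Emrah, Janjigian and Sepp\"al\"ainen \cite{EJS}. The exchange of paths in Sec.~\ref{sec:onestep} is that of Karlin and McGregor \cite{KM}.

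\subsection{The hit kernel}

For real $z>w$ write $m=z-w$. Let $\fW_{z,w}$ be the $\sigma$-finite law of the path $\gamma=u-B^{z,w}$, where $u$ is distributed according to $e^{mu}\dd u$. By the Cameron-Martin formula, its marginal on any interval $[a,b]$ is
\begin{equation}\label{eq:W}
e^{z\gamma(a)+az^2-w\gamma(b)-bw^2}\,\fW(\dd\gamma),
\end{equation}
where $\fW$ is Wiener measure on $[a,b]$ with Lebesgue distributed starting point. Outside $[a,b]$ the path continues by independent Brownian increments, with slope $-2z$ on the left and $-2w$ on the right. In particular $\gamma(x)$ has density $e^{mu+x(z^2-w^2)}\dd u$, and $\gamma(x)-\gamma(x+\cdot)$ is an independent copy of $B^{z,w}$.

The \emph{hit kernel} of a function $g$ is
\begin{equation}\label{eq:K}
K^g(z,w)=\fW_{z,w}\big(\sup(g-\gamma)\ge0\big)=m^{-1}\,\ee\exp\big(m\sup(g+B^{z,w})\big).
\end{equation}
It is the two-sided Laplace transform of the Brownian scattering operator of \cite{flat,fixedpt}. Put $g_n=\sup_{[n,n+1]}g$. Hitting at a single point gives a lower bound, and a union bound over unit intervals gives an upper bound:
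\begin{equation}\label{eq:Kbounds}
\sup_{x}e^{mg(x)+x(z^2-w^2)}\le mK^g(z,w)\le e^{C(1+z^2+w^2)}\sum_{n\in\zz}e^{mg_n+n(z^2-w^2)}.
\end{equation}
Here and below $c,C$ are positive constants which may change from line to line. Given the initial data, define
\[
M_t(z,w)=e^{-t(z^3-w^3)/3}K^{h_t}(z,w).
\]
Martingales refer to the completed filtration $\mathcal F_t$ generated by $\cL$ on the time interval $[0,t]$. Thm.~\ref{thm:main} will be deduced from the following statement.

\begin{thm}\label{thm:minors}
Assume \textup{(L)}, \textup{(B)} and \textup{(V)}. Let $g$ be continuous, with $g(x)/|x|\to-\infty$ as $|x|\to\infty$. Then for every $n$ and all $z_1,\dots,z_n>0>w_1,\dots,w_n$, the process $\det[M_t(z_i,w_j)]_{i,j=1}^n$ is a continuous martingale.
\end{thm}

\subsection{Why the minors are martingales}

This subsection is only a guide to the proof.

The case $n=1$ follows \cite{PNG}. The evolution can be moved from $g$ to the test path $\gamma$, which is invariant except for its behavior at $\pm\infty$. The two ends contribute the factors $e^{tz^3/3}$ and $e^{-tw^3/3}$.

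By It\^o's formula, the general case then reduces to the identity
\begin{equation}\label{eq:bracket}
\langle M(z_1,w_1),M(z_2,w_2)\rangle=\langle M(z_1,w_2),M(z_2,w_1)\rangle
\end{equation}
between quadratic covariations. It says that the increments of $M$ behave like rank one matrices.

In time $\ep$ the interface moves by about $r=\ep^{1/3}$, and the movement is correlated over distances of order $r^2$. The increment of the difference of the two sides of \eqref{eq:bracket} is an integral, over pairs of test paths, of the covariance of their hit indicators. Pairs which cross well above the interface cancel when their tails are exchanged. Pairs which never approach the interface at a common place are uncorrelated.

For the remaining pairs, consider the first place where both paths are close to the interface. There are $r^{-2}$ choices for it, and the two heights contribute a factor $r^2$. To its left, the two paths and the interface are three Brownian motions which avoid each other, and this costs $r^3$. To its right, keeping one path above the interface costs $r$. The total is $r^4=\ep^{4/3}$, which is $o(\ep)$.

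\section{Linear evolution of the hit kernel}\label{sec:linear}

From now on $\cL$ satisfies (L), (B) and (V), unless we say otherwise. The axioms are preserved by skew time reversal and by \eqref{eq:123}. So every statement also holds for $\cL^*$, and bounds with universal constants at time $1$ can be rescaled to any time. The goal of this section is the following identity and its consequences for $M$.

\begin{prop}\label{prop:rains}
For all $z,w\in\rr$, $t>0$ and measurable $F\ge0$ on $C(\rr)$,
\[
\ee\big[e^{(z-w)h^{z,w}_t(0)}F(\bar h^{z,w}_t)\big]=e^{t(z^3-w^3)/3}\,\ee F(B^{z,w}).
\]
\end{prop}

We first prove an inequality. It implies tail bounds, and these turn it into an equality.

\subsection{Initial data with two slopes}

\begin{lem}\label{lem:ineq}
Assume only \textup{(L)} and \textup{(B)}. There are finite constants $C_t(z,w)$ such that, for all measurable $F\ge0$,
\begin{equation}\label{eq:ineq}
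\ee\big[e^{(z-w)h^{z,w}_t(0)}F(\bar h^{z,w}_t)\big]\le C_t(z,w)\,\ee F(B^{z,w}).
\end{equation}
If \textup{(V)} also holds, one can take $C_t(z,w)=e^{t(z^3-w^3)/3}$.
\end{lem}

\begin{proof}
It is enough to treat bounded continuous $F\ge0$ depending on the restriction to a compact interval $J\ni0$. Let $\theta_0=w,\theta_1,\dots,\theta_n=z$ be equally spaced. For $\ell>0$ put
\[
\rho(f)=Z^{-1}\exp\Big((z-w)f(0)+\sum_{i=1}^n(\theta_{i-1}-\theta_i)f(i\ell)\Big),
\]
with $Z$ chosen so that $\ee\rho(B^{z,z})=1$. The coefficients add up to zero, so $\rho(f)=\rho(\bar f)$.

Start from $h_0=B^{z,z}$ and let $\tilde\pp=\rho(h_0)\pp$. Under $\tilde\pp$ the metric keeps its law and is independent of $h_0$, while $h_0$ is a Brownian motion with drift $2\theta_{i-1}$ on $[(i-1)\ell,i\ell]$ and drift $2z$ elsewhere. Write $X=h_t-h_0$. For large $\ell$, (B) gives
\begin{equation}\label{eq:tilt}
\tilde\ee\Big[e^{(z-w)X(0)}F(\bar h_t)\prod_{i=1}^ne^{(\theta_{i-1}-\theta_i)X(i\ell)}\Big]=\ee\big[\rho(h_t)F(\bar h_t)\big]=\ee F(B^{z,w}).
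\end{equation}

We claim that under $\tilde\pp$, as $\ell\to\infty$, the variables $h_t|_J,X(\ell),\dots,X(n\ell)$ converge in law to independent copies of $h^{z,w}_t|_J$ and $h_t^{\theta_{i-1},\theta_i}(0)$, $i=1,\dots,n$.

Recentered at $i\ell$, the initial data is at most $B(x)+A|x|$, for a Brownian motion $B$ and $A=2(|z|\vee|w|)$. The solution started from $B(x)+(A+1)|x|$ is the maximum of two of the solutions in (B), so it is bounded on $J$. So is $\cL(0,0;\cdot,t)$. Hence restricting the suprema to $|x-i\ell|\le R$ changes nothing, outside an event whose probability tends to $0$ as $R\to\infty$, uniformly in $\ell$. The same is true for the limiting variables. For $\ell>2R$ each restricted supremum has a law which does not depend on $\ell$, and different ones use independent increments of $h_0$. They are asymptotically independent by the first half of (L). This proves the claim.

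Fatou's lemma applied to \eqref{eq:tilt} now gives \eqref{eq:ineq}, with
\[
C_t(z,w)^{-1}=\prod_{i=1}^n\ee\exp\big((\theta_{i-1}-\theta_i)h_t^{\theta_{i-1},\theta_i}(0)\big).
\]

Assume (V). The variable $h^{a,b}_t(0)$ is convex in $(a,b)$. It is at most $h_t^{a,a}(0)\vee h_t^{b,b}(0)$, and it is at least $2h_t^{\theta,\theta}(0)-h_t^{b,a}(0)$ with $\theta=(a+b)/2$. Its mean is therefore finite and convex, hence continuous, and it equals $\theta^2t$ at $a=b=\theta$. By Jensen's inequality the logarithm of the product is at least $\sum_i(\theta_{i-1}-\theta_i)\ee h_t^{\theta_{i-1},\theta_i}(0)$. As $n\to\infty$ this converges to $-t\int_w^z\theta^2\dd\theta$.
\end{proof}

Taking $F(f)=e^{(z-w)f(y)}$ gives
\begin{equation}\label{eq:mgf}
\ee\,e^{(z-w)h_t^{z,w}(y)}\le C_t(z,w)\,e^{y(z^2-w^2)}.
\end{equation}

\subsection{A priori bounds}

Let $g$ be any function and let $z>w$. In $\sup_{x,y}\{g(x)+\cL(x,0;y,t)+B^{z,w}(y)\}$ we can take the supremum over $y$ first. So if $h^*$ is the evolution of $B^{z,w}$ under $\cL^*$, then
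\begin{equation}\label{eq:dual}
\ee K^{h_t}(z,w)=m^{-1}\,\ee\Big[e^{mh_t^*(0)}\exp\big(m\sup(g+\bar h^*_t)\big)\Big].
\end{equation}
By Lem.~\ref{lem:ineq} for $\cL^*$, this is at most $e^{t(z^3-w^3)/3}K^g(z,w)$. By \eqref{eq:comp} and the independence of increments, $M_t(z,w)$ is then a nonnegative supermartingale. Apply the maximal inequality along rational times, and use \eqref{eq:Kbounds} and the lower semi-continuity of $h_t(x)$ in $t>0$. The result is
\begin{equation}\label{eq:doob}
\pp\Big(\sup_{t\le T,\,x\in\rr}\{mh_t(x)+x(z^2-w^2)\}>u\Big)\le mK^g(z,w)\,e^{T(z^3-w^3)/3-u}.
\end{equation}

\begin{lem}\label{lem:apriori}
There are universal constants $c,C$ and random variables $\Xi_n\ge0$, $n\in\zz$, with $\pp(\Xi_n>u)\le Ce^{-cu^{3/2}}$, such that for all $x\in[n,n+1]$, $p\in\rr$ and $s\in(0,1]$,
\begin{gather}
\cL(x,0;p,s)\vee\cL(p,1-s;x,1)\le\Xi_n-c(x-p)^2,\label{eq:up}\\
\max_{q\in\rr}\cL(q,0;x,1)\ge-\Xi_n.\label{eq:low}
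\end{gather}
\end{lem}

\begin{proof}
We may take $n=0$. Let $g$ be $0$ on $[0,1]$ and $-\infty$ elsewhere. For integers $k\ge1$, both $kK^g(k,0)$ and $kK^g(0,-k)$ are at most $2e^{k^2}$. By \eqref{eq:doob} with $u=3k^3$, we have $h_s(p)\le3k^2-k|p|$ for all $s\le1$ and all $p$, outside an event of probability $4e^{-k^3}$. So this holds for all $k\ge k_0$, where $\pp(k_0>k)\le Ce^{-k^3}$. Choosing $k=k_0\vee\lceil|p|/6\rceil$ gives $h_s(p)\le Ck_0^2-cp^2$. This is the first bound in \eqref{eq:up}. The second one is the same statement for $\cL^*$.

Next we bound $H=h_1^{0,0}$ from below. Let $\lambda\ge1$ and $y=-2\lambda$. Let $E$ be the event that the supremum defining $h_1^{0,\lambda}(y)$ equals the supremum over $x\ge0$. On $E$ we have $h_1^{2\lambda,\lambda}(y)\ge h_1^{0,\lambda}(y)$, because the two initial conditions agree on $x\ge0$. By Cauchy-Schwarz and \eqref{eq:mgf},
\begin{equation}\label{eq:EJS}
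\pp(E)\le\Big(\ee\,e^{\lambda h_1^{2\lambda,\lambda}(y)}\;\ee\,e^{-\lambda h_1^{0,\lambda}(y)}\Big)^{1/2}\le e^{\lambda^3+y\lambda^2}=e^{-\lambda^3}.
\end{equation}
Off $E$ we have $H(y)\ge h_1^{0,\lambda}(y)$. Moreover $\pp(h_1^{0,\lambda}(y)\le-3\lambda^2)\le e^{-\lambda^3}$, again by \eqref{eq:mgf}. Since $H$ has Brownian increments, it follows that
\[
\pp\Big(\inf_{[0,1]}H\le-4\lambda^2\Big)\le Ce^{-c\lambda^3}.
\]
Finally, apply \eqref{eq:up} to one half of $\cL$ in the definition of $H$. For $x\in[0,1]$ this gives
\[
H(x)\le\tfrac12\max_q\cL(q,0;x,1)+\tfrac12\Xi_0+\sup_{q\in\rr,\,x'\in[0,1]}\big\{B(q)-\tfrac c2(q-x')^2\big\}.
\]
The last supremum has upper tail $Ce^{-cu^{3/2}}$. So \eqref{eq:low} holds after enlarging $\Xi_0$.
\end{proof}

\begin{proof}[Proof of Prop.~\ref{prop:rains}]
By rescaling we may take $t=1$. For any continuous $f$, Lem.~\ref{lem:apriori} gives
\[
|h_1(0;f)|\le3\Xi_0+\sup_x\{|f(x)|-cx^2\}.
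\]
Hence, in \eqref{eq:tilt} with $n=1$, all exponential moments of $X(0)$ and $X(\ell)$ are bounded uniformly in $\ell$. We can therefore pass to the limit with equality:
\[
\ee\big[e^{(z-w)h^{z,w}_1(0)}F(\bar h^{z,w}_1)\big]\;\ee\,e^{(w-z)h_1^{w,z}(0)}=\ee F(B^{z,w}).
\]
The second factor is at most $e^{-(z^3-w^3)/3}$ by \eqref{eq:mgf}. This gives the reverse of \eqref{eq:ineq}.
\end{proof}

\subsection{The martingale}

Write $\|g\|_\theta=\sup_x\{g(x)+\theta|x|\}$. By \eqref{eq:Kbounds},
\begin{equation}\label{eq:Knorm}
K^g(z,w)\le C(z,w,\theta)\,e^{m\|g\|_\theta}\qquad\text{if }\theta>|z+w|.
\end{equation}

\begin{prop}\label{prop:mart}
Let $g$ be continuous with $\|g\|_\theta<\infty$, and let $0<\theta'<\theta$.
\begin{itemize}
\item[(i)] For all $m,T>0$ there is a $C$, independent of $g$, such that
\[
\pp\Big(\sup_{t\le T}\|h_t\|_{\theta'}>\|g\|_\theta+u\Big)\le Ce^{-mu}.
\]
\item[(ii)] Almost surely $h_t(y)$ is jointly continuous on $t>0$.
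\item[(iii)] If $z>0>w$ and $|z+w|<\theta$, then $M_t(z,w)$, $t\ge0$, is a continuous martingale. Its supremum over $[0,T]$ has all moments.
\end{itemize}
\end{prop}

\begin{proof}
Part (i) is \eqref{eq:doob} with $z-w=m$ and $z+w=\pm\theta'$, combined with \eqref{eq:Knorm}.

By Borel-Cantelli, $\Xi_n=O(\log|n|)$. Since $g$ is bounded above, the rescaled form of \eqref{eq:up} shows that, locally in $(t,y)$, the supremum defining $h_t(y)$ can be restricted to a compact set. This gives (ii).

The martingale property follows from \eqref{eq:dual} and Prop.~\ref{prop:rains}, and the moments are finite by (i) and \eqref{eq:Knorm}. Continuity at $t>0$ follows from (i), (ii) and dominated convergence in \eqref{eq:K}. As $t\searrow0$, $M_t$ converges almost surely and in $L^1$ to an $\mathcal F_{0+}$-measurable limit. Now $\mathcal F_{0+}$ is independent of the restriction of $\cL$ to times $[\delta,\infty)$ for every $\delta>0$, and by continuity these restrictions generate $\mathcal F_\infty$. So $\mathcal F_{0+}$ is trivial, and the limit equals its mean $M_0$.
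\end{proof}

\section{The rank one property}\label{sec:rank}

Fix $z_1,z_2>0>w_1,w_2$ and put $\theta=2+\max_{i,j}|z_i+w_j|$. We abbreviate $K^g_{ij}=K^g(z_i,w_j)$, and similarly $\fW_{ij}$ and $M_{ij}$. For deterministic initial data $g$ define
\[
\varrho_\ep(g)=\Cov\big(K^{h_\ep}_{11},K^{h_\ep}_{22}\big)-\Cov\big(K^{h_\ep}_{12},K^{h_\ep}_{21}\big).
\]
The main estimate of the article is the following.

\begin{prop}\label{prop:onestep}
Let $G=B^{\theta,-\theta}$. For each $R$ there is a $C$ such that, for all small $\ep$,
\[
\ee\big[|\varrho_\ep(G)|\,;\ \|G\|_\theta\le R\big]\le C\ep^{11/10}.
\]
\end{prop}

Throughout the section we use the scales
\[
r=\ep^{3/10},\qquad\eta=\ep^{5/8},\qquad\ell=\ep^{-1}.
\]
They are chosen so that $r/\ep^{1/3}$, $r^2/\eta$ and $\eta^2/(r\ep)$ are all negative powers of $\ep$. A quantity is \emph{negligible} if it is $O(\ep^p)$ for every $p$, with constants depending only on $p$, $R$ and the $z_i,w_j$.

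\subsection{Finite range of dependence}

By Lem.~\ref{lem:apriori}, rescaled to time $\ep$, there is an event $\Omega_\ep$ with $\pp(\Omega_\ep^c)$ negligible on which
\begin{equation}\label{eq:good}
\cL(x,0;p,s)\vee\cL(p,\ep-s;x,\ep)\le\frac r2-\frac{c(x-p)^2}\ep,\qquad\max_q\cL(q,0;x,\ep)\ge-\frac r2
\end{equation}
for all $|x|\le2\ell$, $p\in\rr$ and $s\in(0,\ep]$. For $|x|,|y|\le2\ell$ put
\[
\hat\cL(x,y)=\cL(x,0;y,\ep)\vee(-2r).
\]
The next lemma is the only place where the second half of (L) is used.

\begin{lem}\label{lem:range}
Let $a\in\rr$. Let $X$ and $Y$ be $[0,1]$-valued functions of $(\hat\cL(x,y))_{x,y\le a-\eta}$ and of $(\hat\cL(x,y))_{x,y\ge a+\eta}$, respectively. Then $|\Cov(X,Y)|\le3\pp(\Omega_\ep^c)$ for small $\ep$.
\end{lem}

\begin{proof}
By \eqref{eq:comp}, $\cL(x,0;y,\ep)$ is the supremum of the total weights of chains $x=p_0,p_1,\dots,p_n=y$ visited at the times $k\ep/n$. Suppose that $\Omega_\ep$ occurs and that a chain has weight larger than $-2r$. For $0<k<n$,
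\[
-2r<\cL(x,0;p_k,k\ep/n)+\cL(p_k,k\ep/n;y,\ep)\le r-c(x-p_k)^2/\ep,
\]
and so $|x-p_k|<\eta/2$.

Therefore $X$ does not change on $\Omega_\ep$ if we allow only chains in $(-\infty,a-\eta/2]$, and $Y$ does not change if we allow only chains in $[a+\eta/2,\infty)$. Call the modified variables $X_n$ and $Y_n$. The strong mixing coefficient is subadditive over independent pairs of $\sigma$-fields \cite[Thm.~5.1]{Bradley}. Applying this to the $n$ time steps gives $|\Cov(X_n,Y_n)|\le n\alpha(\ep/n,\eta/2)$. By (L) this tends to $0$ as $n\to\infty$ with $\ep$ fixed.
\end{proof}

\subsection{One time step}\label{sec:onestep}

\begin{proof}[Proof of Prop.~\ref{prop:onestep}]
Call a function $f$ \emph{regular} if $|f(x)-f(x')|\le r/2$ for all $x,x'\in[-2\ell,2\ell]$ with $|x-x'|\le4\eta$. A Brownian motion with bounded drift is regular outside an event of negligible probability. By Prop.~\ref{prop:mart}(i) and \eqref{eq:Knorm}, $|\varrho_\ep(g)|\le C$ whenever $\|g\|_\theta\le R$. So we may fix a regular $g$ with $g(0)=0$ and $\|g\|_\theta\le R$. We average over $g$ only in the last step.

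\smallskip\noindent\emph{Step 1: localization.}
For $|y|\le\ell$ let $\tilde h(y)$ be the point of $[g(y)-r,g(y)+r]$ closest to
\[
\max_{|x-y|\le\eta}\{g(x)+\hat\cL(x,y)\}.
\]
For $|y|>\ell$ put $\tilde h(y)=-\infty$.

On $\Omega_\ep$ we have $\tilde h=h_\ep$ on $[-\ell,\ell]$. Indeed, by \eqref{eq:good}, a maximizer of $\cL(\cdot,0;y,\ep)$ lies within $\eta$ of $y$. So the maximum of $g(x)+\cL(x,0;y,\ep)$ over $|x-y|\le\eta$ lies in $[g(y)-r,g(y)+r]$, and replacing $\cL$ by $\hat\cL$ does not affect it. If $|x-y|>\eta$, then $g(x)-g(y)\le r|x-y|/\eta$. This follows from regularity, together with $g\le R$ and $g(0)=0$ when $|x|>2\ell$. By \eqref{eq:good}, such $x$ give values below $g(y)-r$.

By \eqref{eq:Kbounds}, hits outside $[-\ell,\ell]$ contribute at most $C\exp((z_i-w_j)\|h_\ep\|_{\theta-1}-c\ell)$ to $K_{ij}^{h_\ep}$. Together with the moment bounds, this shows that $K_{ij}^{h_\ep}-K_{ij}^{\tilde h}$ is negligible in $L^2$.

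For deterministic paths $\gamma,\gamma'$ let $N(\gamma)$ be the indicator that $\gamma>\tilde h$ everywhere, and put $Q(\gamma,\gamma')=\Cov(N(\gamma),N(\gamma'))$. Up to a negligible error,
\begin{equation}\label{eq:rho}
\varrho_\ep(g)=\int Q\,\dd\mu_1-\int Q\,\dd\mu_2,\qquad\mu_1=\fW_{11}\otimes\fW_{22},\quad\mu_2=\fW_{12}\otimes\fW_{21}.
\end{equation}
Put $S(\gamma)=\{y\in[-\ell,\ell]:\gamma(y)\le g(y)+r\}$. The indicator $N(\gamma)$ depends only on the values of $\tilde h$ on $S(\gamma)$. It is deterministic unless $\gamma$ belongs to
\[
\cT=\{\gamma:\ S(\gamma)\ne\emptyset,\ \gamma>g-r\text{ on }[-\ell,\ell]\}.
\]
So $Q$ vanishes off $\cT^2$. We have $\fW_{ij}(\cT)\le K_{ij}^{g+r}\le C$. By Cauchy-Schwarz in \eqref{eq:K}, the irregular paths in $\cT$ have negligible measure.

\smallskip\noindent\emph{Step 2: pairs which meet above the interface.}
Let $\sigma$ be the first $x\in[-\ell,\ell]$ with $\gamma(x)=\gamma'(x)\ge g(x)+3r$, and let $\sigma=\infty$ if there is none. On $\{\sigma<\infty\}$ let $\iota$ be the involution which exchanges the two paths to the right of $\sigma$. By \eqref{eq:W} and the strong Markov property, $\iota$ exchanges the restrictions of $\mu_1$ and $\mu_2$ to $\{\sigma<\infty\}$. The contribution of this set to \eqref{eq:rho} is therefore
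\begin{equation}\label{eq:swap}
\int_{\{\sigma<\infty\}}(Q-Q\circ\iota)\,\dd\mu_1.
\end{equation}

The product $N(\gamma)N(\gamma')$ depends only on $\gamma\wedge\gamma'$, so it is invariant under $\iota$. Suppose that $\gamma$ and $\gamma'$ are regular. Then both are at least $g+2r$ on $[\sigma-4\eta,\sigma+4\eta]$. Hence $N(\gamma)=N_-(\gamma)N_+(\gamma)$, where $N_-$ checks the inequality $\gamma>\tilde h$ to the left of $\sigma-4\eta$ and $N_+$ checks it to the right of $\sigma+4\eta$. The same factorization holds for $\gamma'$ and for the two exchanged paths. By Lem.~\ref{lem:range}, the product $\ee N(\gamma)\,\ee N(\gamma')$ and its counterpart for the exchanged paths both differ negligibly from
\[
\ee N_-(\gamma)\;\ee N_+(\gamma)\;\ee N_-(\gamma')\;\ee N_+(\gamma').
\]
So $Q-Q\circ\iota$ is negligible at every regular pair, and also at the image of every regular pair.

The integrand in \eqref{eq:swap} vanishes unless the pair or its image lies in $\cT^2$. That set has $\mu_1$-measure at most $\mu_1(\cT^2)+\mu_2(\cT^2)\le C$. Outside a part of it of negligible measure, the pair or its image is regular. Thus \eqref{eq:swap} is negligible.

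\smallskip\noindent\emph{Step 3: pairs which approach the interface at different places.}
Let $\tau$ be the first $x\in[-\ell,\ell]$ with $\gamma(x)\vee\gamma'(x)\le g(x)+3r$, and let $\tau=\infty$ if there is none. Consider a regular pair with $\tau=\infty$. Within distance $4\eta$ of $S(\gamma)$ we have $\gamma\le g+2r$. So $S(\gamma)$ and $S(\gamma')$ are at distance more than $4\eta$ from each other.

Cut $S(\gamma)\cup S(\gamma')$ at its gaps of length more than $4\eta$. This gives at most $\ell/\eta$ clusters, each contained in one of the two sets. Both $N(\gamma)$ and $N(\gamma')$ are products of indicators attached to their clusters. By repeated use of Lem.~\ref{lem:range}, the three expectations in $Q$ factor over the clusters up to negligible errors. So $Q$ is negligible for these pairs.

\smallskip\noindent\emph{Step 4: the remaining pairs.}
We are left with regular pairs in $\cT^2$ for which $\sigma=\infty$ and $\tau<\infty$. For these we use $|Q|\le1$ and bound their measure. Pairs with $|\tau|>\ell-2$ have negligible measure by \eqref{eq:Kbounds}. For the others, let $x$ be the point of $\eta\zz$ in $[\tau-\eta,\tau)$. The paths do not meet in $[-\ell,\tau)$, since a meeting there would lie above $g+3r$ and would make $\sigma$ finite. The pair therefore belongs to the event $E_x$ defined by three conditions:
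\begin{itemize}
\item[(a)] $\gamma(x)$ and $\gamma'(x)$ lie in $(g(x)-r,g(x)+4r]$;
\item[(b)] no two of the paths $g-r$, $\gamma$, $\gamma'$ meet in $[x-1,x]$;
\item[(c)] $\gamma>g-r$ on $[x,x+1]$.
\end{itemize}

Now take $g=G$ and average. Under $\mu_1$ or $\mu_2$, the joint density of $(\gamma(x),\gamma'(x))$ on the range (a) is at most $Ce^{-c|x|}$, because $G(x)\le R-\theta|x|$. The relative heights $\gamma(x)-G(x)$ and $\gamma'(x)-G(x)$ range over a square of area $25r^2$.

Given the relative heights, (b) and (c) concern only the increments of $G,\gamma,\gamma'$ away from $x$. These are independent two-sided Brownian motions with bounded drifts. Without the drifts, (b) and (c) are independent. The probability of (b) is then at most $Cr^3$, by the Karlin-McGregor formula for three Brownian motions started within distance $5r$ of each other (see \cite{Grabiner}). The probability of (c) is at most $Cr$. The Cameron-Martin densities on $[x-1,x+1]$ are bounded in every $L^p$, so by H\"older's inequality the probability with the drifts is at most $C(r^4)^{19/20}$. Summing over $x$ gives
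\[
\sum_{x\in\eta\zz}\ee\big[(\mu_1+\mu_2)(E_x)\,;\ \|G\|_\theta\le R\big]\le C\eta^{-1}r^{29/5}=C\ep^{223/200}\le C\ep^{11/10}.\qedhere
\]
\end{proof}

\subsection{Minors}

\begin{proof}[Proof of Thm.~\ref{thm:minors}]
We start with the initial data $G$. Almost surely $\|G\|_{3\theta/2}<\infty$, so Prop.~\ref{prop:mart} applies conditionally on $G$. Put
\[
A=\langle M_{11},M_{22}\rangle-\langle M_{12},M_{21}\rangle,\qquad\beta=\tfrac13(z_1^3+z_2^3-w_1^3-w_2^3).
\]
Divide an interval $[t_0,T]$, with $t_0>0$, by points $t_k$ into steps of length $\ep$. By the martingale and Markov properties, conditionally on $G$,
\begin{equation}\label{eq:sum}
\sum_k\ee\big[A_{t_{k+1}}-A_{t_k}\,\big|\,\mathcal F_{t_k}\big]=\sum_ke^{-\beta t_{k+1}}\varrho_\ep(h_{t_k}).
\end{equation}
The left hand side converges to $A_T-A_{t_0}$ as $\ep\to0$. Indeed, the mean square of the difference is at most $\ee\sum_k(A_{t_{k+1}}-A_{t_k})^2$, and $A$ is continuous with square integrable total variation.

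To treat the right hand side, let $\mathcal G_R=\{f:|f(0)|\le R,\ \|\bar f\|_\theta\le R\}$. Adding a constant $a$ to $f$ multiplies $\varrho_\ep(f)$ by $e^{(z_1+z_2-w_1-w_2)a}$. So for $t\le T$, Props.~\ref{prop:rains} and \ref{prop:onestep} give
\begin{align*}
\ee\big[|\varrho_\ep(h_t)|\,;\ h_t\in\mathcal G_R\big]&\le C\,\ee\big[e^{2\theta h_t(0)}|\varrho_\ep(\bar h_t)|\,;\ \|\bar h_t\|_\theta\le R\big]\\
&=Ce^{2t\theta^3/3}\,\ee\big[|\varrho_\ep(G)|\,;\ \|G\|_\theta\le R\big]\le C\ep^{11/10}.
\end{align*}
By Prop.~\ref{prop:mart}, the probability that $h_t\in\mathcal G_R$ for all $t\in[t_0,T]$ tends to $1$ as $R\to\infty$. Hence the right hand side of \eqref{eq:sum} tends to $0$ in probability. Letting $t_0\to0$ we get $A\equiv0$.

Write $D(g)=K^g_{11}K^g_{22}-K^g_{12}K^g_{21}$. We have shown that
\begin{equation}\label{eq:D}
\ee\,D\big(h_t(\cdot\,;g)\big)=e^{\beta t}D(g)
\end{equation}
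for almost every $g$ with respect to the law of $G$. The identity is preserved when a constant is added to $g$.

Now let $g$ be as in the theorem. With positive probability $|G-\bar g|\le1/n$ on $[-n,n]$ and $\|G\|_\theta\le\|\bar g\|_\theta+2$. So $g$ is a locally uniform limit of functions $g^{(n)}$ which satisfy \eqref{eq:D} and lie below a common function $a-\theta|x|$. By \eqref{eq:up}, $h_t(\cdot\,;g^{(n)})\to h_t(\cdot\,;g)$ locally uniformly. These solutions lie below the one started from $a-\theta|x|$. Dominated convergence, justified by Prop.~\ref{prop:mart}, gives \eqref{eq:D} for $g$.

The class of initial data in the theorem is preserved by the evolution, again by Prop.~\ref{prop:mart}. So \eqref{eq:D} says that $M_{11}M_{22}-M_{12}M_{21}$ is a martingale, and this is \eqref{eq:bracket}. Finally, the second derivative $\partial^2\det/\partial M_{ij}\partial M_{kl}$ is antisymmetric in $j,l$, while $\langle M_{ij},M_{kl}\rangle$ is symmetric in $j,l$. By It\^o's formula every minor is a local martingale. It is a martingale by Prop.~\ref{prop:mart}(iii).
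\end{proof}

\section{Identification of the transition probabilities}\label{sec:ident}

\subsection{The Fredholm determinant}

Let $\DL$ be the directed landscape. Fix $y_1<\dots<y_n$ and $r_1,\dots,r_n\in\rr$, and put
\[
U_s(g)=\pp\Big(\sup_x\{g(x)+\DL(x,0;y_i,s)\}\le r_i,\ i=1,\dots,n\Big).
\]
These are the transition probabilities of the KPZ fixed point \cite{NQR}. If $g^{(k)}$ increases pointwise to $g$, then $U_s(g^{(k)})$ decreases to $U_s(g)$.

We need two known results. The first is the formula of \cite{fixedpt} (see also \cite{KP}). If $g$ is upper semi-continuous and equals $-\infty$ outside $[a,b]$, then $U_s(g)$ is the Fredholm determinant $\det(I-\fK)$ on $\bigoplus_iL^2(r_i,\infty)$, where
\begin{equation}\label{eq:MQR}
\fK_{ij}=-\uno{i<j}\,e^{(y_j-y_i)\partial^2}+e^{-s\partial^3/3+(a-y_i)\partial^2}\,P^{\mathrm{hit}(g)}_{a,b}\,e^{s\partial^3/3+(y_j-b)\partial^2}.
\end{equation}
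Here $P^{\mathrm{hit}(g)}_{a,b}$ is the Brownian transition density on $[a,b]$, restricted to paths which hit the hypograph of $g$.

The second is the theorem of \cite{DZ}, in the following form. A growth metric is the directed landscape if, for every $t>0$ and every initial condition $g$ of the KPZ fixed point, $h_t(\cdot\,;g)$ has the finite dimensional distributions of the fixed point at time $t$.

The next statement, proved in Appdx.~\ref{sec:app}, rewrites \eqref{eq:MQR} in terms of $K^g$. Let $\Gamma=\{1+\rho e^{\pm\I\pi/3}:\rho\ge0\}$, and orient both $\Gamma$ and $-\Gamma$ upwards.

\begin{prop}\label{prop:fred}
Let $g$ be continuous with $g(x)\le A-x^2/(4T)$. Then $K^g$ extends holomorphically to $\re z>0>\re w$, with local bounds depending only on $A$ and $T$. For $s\ge13T$, $U_s(g)$ is given by the Fredholm series of $\det(I-\fK^g_s)$, where
\begin{multline}\label{eq:kernel}
(\fK^g_s)_{ij}(u,v)=-\uno{i<j}\,e^{(y_j-y_i)\partial^2}(u,v)\\
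+\frac1{(2\pi\I)^2}\int_\Gamma\dd z\int_{-\Gamma}\dd w\;e^{s(z^3-w^3)/3-y_iz^2+y_jw^2-uz+vw}K^g(z,w).
\end{multline}
The contour integrals, the integrals in the Fredholm series, and the series itself converge absolutely. For fixed $A$ and $T$ they are dominated uniformly over such $g$ and over bounded sets of $s\ge13T$.
\end{prop}

\subsection{The backward equation}

\begin{prop}\label{prop:backward}
If $g$ is continuous and bounded above, and $s\ge13T$, then $\ee\,U_s(h_T)=U_{s+T}(g)$.
\end{prop}

\begin{proof}
Both sides are continuous along the increasing sequence $g(x)-x^4/k$. So we may assume that $g(x)/x^2\to-\infty$.

By \eqref{eq:Kbounds}, $K^g(k,0)$ and $K^g(0,-k)$ are then at most $e^{o(k^3)}$. Apply \eqref{eq:doob} with $u=Tk^3$, and then Borel-Cantelli. Almost surely, for all large integers $k$, we have $h_t(x)\le Tk^2-k|x|$ for all $t\le T$ and all $x$. Optimizing in $k$ gives
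\[
h_t(x)\le A-x^2/(4T),\qquad t\le T,\ x\in\rr,
\]
with a random finite $A$. So Prop.~\ref{prop:fred} applies along almost every trajectory, uniformly in $t\le T$.

Let $\cM$ be the space of continuous complex local martingales on $[0,T]$ with deterministic initial value. It is closed under almost sure uniform limits. We will use this fact repeatedly, so no moment bound on $A$ is needed.

By Vitali's theorem, $(z,w)\mapsto M(z,w)$ is almost surely a holomorphic map from $\{\re z>0>\re w\}$ to $C[0,T]$. At real arguments its minors lie in $\cM$, by Thm.~\ref{thm:minors}. Their Taylor coefficients at a real point are limits of finite differences, so these also lie in $\cM$. Every point of the domain lies in a polydisc with real center contained in the domain. Summing the Taylor series shows that the minors lie in $\cM$ at all complex arguments.

Now consider $\fK^{h_t}_{s+T-t}$. Its first term in \eqref{eq:kernel} is deterministic and does not depend on $t$. Its second term is the integral of $M_t(z,w)$ against a function of $(i,u,z)$ times a function of $(j,v,w)$, neither of which depends on $t$. By multilinearity, each minor of this kernel is a constant plus a finite linear combination of absolutely convergent integrals of minors of $M_t$. Approximating by Riemann sums shows that it lies in $\cM$. The same then holds for each term of the Fredholm series, and for the sum.

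Thus $U_{s+T-t}(h_t)$ is a local martingale on $[0,T]$. It takes values in $[0,1]$, so it is a martingale.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:main}]
Assume the axioms. Let $g$ be continuous with $g(x)/|x|\to-\infty$, and fix $t>0$. Put $s_k=(13/14)^kt$, so that $s_{k+1}=13(s_k-s_{k+1})$. Prop.~\ref{prop:backward} and the Markov property give
\[
\ee\,U_{s_k}(h_{t-s_k})=U_t(g)\qquad\text{for all }k.
\]
In other words, if $\DL$ is independent of $\cL$, then the function
\[
y\longmapsto\sup_x\{h_{t-s_k}(x)+\DL(x,0;y,s_k)\}
\]
has the finite dimensional distributions of the fixed point at time $t$ started from $g$. By Prop.~\ref{prop:mart}, $h$ is jointly continuous and bounded above near time $t$. The process $\DL(\cdot,0;y,s)$ has the law of $s^{1/3}\DL(s^{-2/3}(\cdot-y),0;0,1)$, which decays parabolically. So the displayed function converges in probability to $h_t(y)$ for each $y$. Hence $h_t(\cdot\,;g)$ has the distributions of the fixed point.

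A function equal to $-\infty$ off a finite set is a decreasing limit of such $g$. The solutions converge along this limit by continuity and \eqref{eq:up}, and the same is true for $\DL$. Any other initial condition is reached by increasing limits, since the supremum can be restricted to a countable dense subset of its graph. So the hypothesis of \cite{DZ} holds, and $\cL$ is the directed landscape.

Conversely, $\DL$ is a growth metric which is invariant under skew time reversal, shears and \eqref{eq:123} \cite{DOV}. It satisfies (B) by \cite{fixedpt,NQR}. The mean of $h^{0,0}_t(0)$ is finite by the tail bounds of \cite{DOV}. It is additive in $t$ and proportional to $t^{1/3}$, so it vanishes, and a shear gives (V).

For (L), scaling gives $\alpha(t,R)=\alpha(1,Rt^{-2/3})$, so it suffices to know that $\alpha(1,R)\le Ce^{-cR}$. Sharper spatial mixing bounds are proved in \cite{HP}. This one can be seen in exponential last passage percolation, which converges to $\DL$ \cite{DV}. Outside an event of probability $Ce^{-cR}$, the rescaled geodesics from $(\pm R,0)$ to $(\pm R,1)$ avoid the line $x=0$ \cite{BSS}. By planarity, the two families of passage times are then attained in the two half-planes, whose weights are independent. The resulting covariance bound passes to the limit.
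\end{proof}

\begin{proof}[Proof of Cor.~\ref{cor:sym}]
We first check that $h_1^{\theta,\theta}(0)$ is integrable. We use \eqref{eq:mgf} with unspecified constants $C_1(z,w)$, which does not require (V). The upper tail is exponential, because
\[
h_1^{\theta,\theta}(0)\le h_1^{\theta+1,\theta}(0)\vee h_1^{\theta,\theta-1}(0).
\]
For the lower tail, repeat the argument of \eqref{eq:EJS} with $h_1^{\theta,\theta+1}$ and $h_1^{\theta+2,\theta+1}$ at $y=-\sqrt u$. It gives
\[
\pp\big(h_1^{\theta,\theta}(y)\le-u\big)\le Ce^{y}+Ce^{-u-(2\theta+1)y}\le Ce^{-\sqrt u}.
\]
The increment of $h_1^{\theta,\theta}$ from $y$ to $0$ is Gaussian with mean and variance $O(\sqrt u)$. Integrability follows.

The function $j(\theta)=\ee h_1^{\theta,\theta}(0)$ is therefore finite and convex, and it is even by reflection symmetry. Scaling gives $\ee h_t^{\theta,\theta}(0)=t^{1/3}j(t^{1/3}\theta)$, while (B) gives $\ee h_n^{\theta,\theta}(0)=nj(\theta)$ for integers $n$. So $j(q\theta)=q^2j(\theta)$ whenever $q^3$ is a positive rational. By continuity, $j(\theta)=\kappa\theta^2$ for some $\kappa\ge0$.

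If $\kappa=0$, the convex function $\theta\mapsto h_1^{\theta,\theta}(0)$ has constant mean, so it is almost surely affine. This is impossible, because it dominates an affine function of every slope. Hence $\kappa>0$, and $\cL(x,s/\kappa;y,t/\kappa)$ satisfies the hypotheses of Thm.~\ref{thm:main}.
\end{proof}

\appendix

\section{The hit kernel at complex arguments}\label{sec:app}

\begin{proof}[Proof of Prop.~\ref{prop:fred}]
Let $H_j$ be the event that $\gamma(x)\le g(x)$ for some $x\in[j,j+1]$. Put $A_{jj}=H_j$. For $j<k$, let $A_{jk}$ be the event that $H_j$ and $H_k$ occur and that no $H_i$ with $j<i<k$ does. For real $z>0>w$, only finitely many $H_j$ occur, $\fW_{z,w}$-almost everywhere. So the indicator of $\bigcup_jH_j$ equals $\sum_j\uno{A_{jj}}-\sum_{j<k}\uno{A_{jk}}$, and \eqref{eq:W} gives
\begin{equation}\label{eq:series}
K^g(z,w)=\sum_{j\le k}\pm\int_{A_{jk}}e^{z\gamma(j)+jz^2-w\gamma(k+1)-(k+1)w^2}\,\fW(\dd\gamma),
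\end{equation}
with the plus sign exactly when $j=k$.

Now let $p=\re z>0$ and $q=-\re w>0$. Let $O_j$ be the oscillation of $\gamma$ on $[j,j+1]$. On $A_{jk}$ we have $\gamma(j)\le g_j+O_j$ and $\gamma(k+1)\le g_k+O_k$. Use the second inequality in the exponent, and integrate over $\gamma(j)$ using the first. The $(j,k)$ term is then bounded in absolute value by
\[
p^{-1}e^{C(1+p^2+q^2)}\;e^{pg_j+|j||z|^2}\;e^{qg_k+(|k|+1)|w|^2}.
\]
Since $g_j\le A-(|j|-1)_+^2/(4T)$, the series converges locally uniformly. This gives the holomorphic extension.

On $\Gamma$ we have $p\ge1$ and $p\ge|z|/2$. Therefore $x|z|^2-px^2/(8T)\le4T|z|^3$ for all real $x$, and similarly for $w$. Summing over $j$ and $k$,
\begin{equation}\label{eq:cubic}
|K^g(z,w)|\le\exp\Big(4T(|z|^3+|w|^3)+C_{A,T}(|z|^2+|w|^2)\Big),\qquad z\in\Gamma,\ w\in-\Gamma.
\end{equation}
On $\Gamma$ we also have $\re z^3=-|z|^3+O(|z|^2)$. Since $s/3>4T$, the double integral in \eqref{eq:kernel} converges absolutely, and it is bounded by $Ce^{-u-v}$ for $u\ge r_i$ and $v\ge r_j$.

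Multiply the $(i,j)$ entry of the kernel by $e^{(iu-jv)/(2n)}$. This does not change the terms of the Fredholm series, and it makes both terms in \eqref{eq:kernel} at most $Ce^{-(u+v)/(4n)}$ in absolute value. Hadamard's inequality then gives the stated convergence and domination.

It remains to identify the sum. For an integer $b$ let $g^b$ be equal to $g$ on $[-b,b]$ and to $-\infty$ elsewhere. Then $K^{g^b}$ is a partial sum of \eqref{eq:series}, and it obeys the same bounds. By \eqref{eq:W} it also equals
\[
\iint e^{zu'-bz^2}\,P^{\mathrm{hit}(g)}_{-b,b}(u',v')\,e^{-wv'-bw^2}\,\dd u'\,\dd v'.
\]
On the contours, the integral of the absolute value of this integrand is at most $e^{C(|z|^2+|w|^2)}$. The kernel of $e^{s\partial^3/3+x\partial^2}$ is $\frac1{2\pi\I}\int_\Gamma e^{s\zeta^3/3+x\zeta^2+\zeta(u-v)}\dd\zeta$, and $e^{-s\partial^3/3+x\partial^2}$ is its transpose. So Fubini's theorem shows that \eqref{eq:MQR} and \eqref{eq:kernel} agree for $g^b$. Letting $b\to\infty$, we have $U_s(g^b)\to U_s(g)$, and the Fredholm series converge by dominated convergence.
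\end{proof}

\begin{thebibliography}{MQR22}

\bibitem[AH23]{AH} A.~Aggarwal and J.~Huang. Strong characterization for the Airy line ensemble. arXiv:2308.11908.

\bibitem[Bra05]{Bradley} R.~C.~Bradley. Basic properties of strong mixing conditions. A survey and some open questions. \emph{Probab. Surv.} 2 (2005).

\bibitem[BSS14]{BSS} R.~Basu, V.~Sidoravicius and A.~Sly. Last passage percolation with a defect line and the solution of the slow bond problem. arXiv:1408.3464.

\bibitem[CZ26]{ChenZhang} K.~Chen and X.~Zhang. Half-space polynuclear growth: a multipoint Fredholm--Pfaffian formula. arXiv:2610.16989.

\bibitem[DOV22]{DOV} D.~Dauvergne, J.~Ortmann and B.~Vir\'ag. The directed landscape. \emph{Acta Math.} 229 (2022).

\bibitem[DV21]{DV} D.~Dauvergne and B.~Vir\'ag. The scaling limit of the longest increasing subsequence. arXiv:2104.08210.

\bibitem[DZ24]{DZ} D.~Dauvergne and L.~Zhang. Characterization of the directed landscape from the KPZ fixed point. arXiv:2412.13032.

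\bibitem[DZ26]{DZhalf} D.~Dauvergne and L.~Zhang. The directed landscape in half-space. arXiv:2604.10020.

\bibitem[EJS23]{EJS} E.~Emrah, C.~Janjigian and T.~Sepp\"al\"ainen. Optimal-order exit point bounds in exponential last-passage percolation via the coupling technique. \emph{Probab. Math. Phys.} 4 (2023).

\bibitem[GJ14]{GJ} P.~Gon\c{c}alves and M.~Jara. Nonlinear fluctuations of weakly asymmetric interacting particle systems. \emph{Arch. Ration. Mech. Anal.} 212 (2014).

\bibitem[GP18]{GP} M.~Gubinelli and N.~Perkowski. Energy solutions of KPZ are unique. \emph{J. Amer. Math. Soc.} 31 (2018).

\bibitem[Gra99]{Grabiner} D.~J.~Grabiner. Brownian motion in a Weyl chamber, non-colliding particles, and random matrices. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 35 (1999).

\bibitem[HP24]{HP} Z.~Himwich and S.~Parekh. The directed landscape is a black noise. arXiv:2404.16801.

\bibitem[KM59]{KM} S.~Karlin and J.~McGregor. Coincidence probabilities. \emph{Pacific J. Math.} 9 (1959).

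\bibitem[MQR21]{fixedpt} K.~Matetski, J.~Quastel and D.~Remenik. The KPZ fixed point. \emph{Acta Math.} 227 (2021).

\bibitem[MQR22]{PNG} K.~Matetski, J.~Quastel and D.~Remenik. Polynuclear growth and the Toda lattice. arXiv:2209.02643.

\bibitem[NQR20a]{NQR} M.~Nica, J.~Quastel and D.~Remenik. One-sided reflected Brownian motions and the KPZ fixed point. \emph{Forum Math. Sigma} 8 (2020).

\bibitem[NQR20b]{NQR-kol} M.~Nica, J.~Quastel and D.~Remenik. Solution of the Kolmogorov equation for TASEP. \emph{Ann. Probab.} 48 (2020).

\bibitem[QR19]{flat} J.~Quastel and D.~Remenik. How flat is flat in random interface growth? \emph{Trans. Amer. Math. Soc.} 371 (2019).

\bibitem[QR22]{KP} J.~Quastel and D.~Remenik. KP governs random growth off a 1-dimensional substrate. \emph{Forum Math. Pi} 10 (2022).

\bibitem[QS23]{QS} J.~Quastel and S.~Sarkar. Convergence of exclusion processes and the KPZ equation to the KPZ fixed point. \emph{J. Amer. Math. Soc.} 36 (2023).

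\bibitem[Rai00]{Rains} E.~M.~Rains. A mean identity for longest increasing subsequence problems. arXiv:math/0004082.

\bibitem[Vir20]{Virag} B.~Vir\'ag. The heat and the landscape I. arXiv:2008.07241.

\bibitem[Zha24]{Zhang} X.~Zhang. Totally asymmetric simple exclusion process in the half-space. arXiv:2409.09974.

\end{thebibliography}

\end{document}
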